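\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\ve{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cR{\mathcal{R}}
\newcommand\PR{\ensuremath{(\mathbf{R})}}
\newcommand\n[2]{\|#1\|_{(#2)}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{Def}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Instability of the nonlinear Schr\"odinger equation in convex domains close to the three dimensional ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth strictly convex domains of $\RR^3$, arbitrarily close to the ball, on which the flow of the defocusing nonlinear Schr\"odinger equation is not uniformly continuous on any ball of the energy space, for almost every power between the cubic and the quintic. For every power $3\le p\le5$, the threshold of uniform wellposedness on these domains is exactly $\frac32-\frac1{p-1}$. In particular it is $1$ for the cubic equation, and the energy critical equation has no Lipschitz flow for small finite energy data. The proof combines linear waves of frequency $N$ which refocus $N^{1-o(1)}$ times with a stability theorem for almost extremizers of Strichartz estimates.
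\end{abstract}

\section{Introduction}

Let $\Omega\subset\RR^3$ be a smooth bounded domain, $\Delta$ its Dirichlet Laplacian, $S(t)=e^{it\Delta}$, and $H^s_D$ the domain of $(-\Delta)^{s/2}$. For $3\le p\le5$ we consider
\begin{equation}\label{NLS}
\left\{\begin{array}{rcl}
i\partial_tu+\Delta u&=&|u|^{p-1}u\quad\text{on }\RR_+\times\Omega,\\
u_{|t=0}&=&u_0,\\
u_{|\RR_+\times\partial\Omega}&=&0.
\end{array}\right.
\end{equation}
Every $u_0\in H^1_0$ gives rise, by Galerkin approximation, to a global \emph{weak solution}. By this we mean a solution in the sense of distributions which is weakly continuous in $H_0^1$ and whose energy $\frac12\|\nabla u\|_2^2+\frac1{p+1}\|u\|_{p+1}^{p+1}$ never exceeds its initial value. Weak solutions conserve the $L^2$ norm.

Burq, G\'erard and Tzvetkov \cite{BGTajm} proved Strichartz estimates in $L^q_tL^r_x$ on closed manifolds, with a loss of $\frac1q$ derivatives. Blair, Smith and Sogge \cite{BSS} obtained the same loss on $\Omega$ for $q>2$, $r<\infty$ and $\frac1q+\frac1r\le\frac12$. With the usual contraction argument, this gives a flow for (\ref{NLS}) which is Lipschitz on bounded subsets of $H^s_D$ when
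\[
s>s_p:=\frac32-\frac1{p-1}.
\]
For $p>3$ the energy space lies below this threshold. In all the geometries where the spectrum could be used, the threshold turned out to be far from optimal. This is the case on the sphere and the torus \cite{BGTens,PTW,IP}, where one reaches the quintic equation in $H^1$, as one does outside a convex obstacle \cite{KVZ}. For radial data on the ball, Anton \cite{An} proved the bilinear estimate
\begin{equation}\label{Ps}
\|S(t)u_0\,S(t)v_0\|_{L^2((0,1)\times\Omega)}\le C\min(N,L)^s\|u_0\|_2\|v_0\|_2
\end{equation}
for $s>\frac12$, where $u_0$ and $v_0$ have frequencies $N$ and $L$. She also showed that (\ref{Ps}) and a gradient version of it, with some $s<1$, give global wellposedness of the cubic equation in $H^1_0$ on the ball. The radial quintic equation is treated in \cite{PTW}. On a general domain, Planchon \cite{Pl} proved (\ref{Ps}) with $s=1$, and global wellposedness of the cubic equation for $s>1$.

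The obstructions we know of in the literature come from scaling \cite{CCT}, or from waves concentrated on a stable geodesic or along the boundary \cite{BGTgafa,Th}. In dimension three none of them reaches the energy space when $p\le 5$. For instance, the whispering gallery modes of the ball only exclude $s<\frac7{12}$ in (\ref{Ps}) (see \cite{An}). One could therefore hope that subquintic equations are semilinear in $H^1_0$, at least on convex domains. We show that this is false.

\begin{Def}
We say that $\Omega$ has the refocusing property \PR{} if there are sequences $N\to\infty$, $\delta\to0$ and $f$, with $\|f\|_2=1$ and $f=\mathbf 1_{\sqrt{-\Delta}\in[N,6N]}f$, such that
\begin{equation}\label{R}
\|S(t)f\|_{L^q((0,\tau);L^r(\Omega))}\ge N^{\frac32-\frac3r-\delta}\Big(\frac\tau N\Big)^{\frac1q}
\end{equation}
for all $1\le q\le\infty$, $2\le r\le\infty$ and $N^{-1}\le\tau\le N^{-\delta}$.
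\end{Def}

\begin{Def}
We say that (\ref{NLS}) is unstable in $H^s_D$ if there is $c>0$ with the following property. For every $\rho>0$ there are times $t_n\to0$ and smooth data $u_0^n,v_0^n$, of norm at most $\rho$ in $H^s_D$, such that $\|u^n_0-v^n_0\|_{H^s_D}\to0$, while all weak solutions with these data satisfy
\[
\|u^n(t_n)-v^n(t_n)\|_{H^s_D}\ge c\rho .
\]
\end{Def}
Here the norm is $+\infty$ outside $H^s_D$. Instability excludes a uniformly continuous flow on any ball centered at $0$, on any time interval. Put
\[
\cD=\{(p,s):\ 3\le p\le5,\ s_p-\tfrac14<s<s_p\}.
\]

\begin{thm}\label{thmNL}
Assume that $\Omega$ has property \PR.
\begin{enumerate}
\item On every line $p=\mathrm{const}$ and on every line $s=\mathrm{const}$, equation (\ref{NLS}) is unstable in $H^s_D$ at almost every point of $\cD$.
\item For every $p\in[3,5]$ and every $s\in[0,s_p)$ there are $t_n\to0$ and smooth data $u_0^n,v_0^n\to0$ in $H^s_D$ such that all corresponding weak solutions satisfy
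\[
\|u^n(t_n)-v^n(t_n)\|_{H^s_D}\,\big/\,\|u^n_0-v^n_0\|_{H^s_D}\to\infty .
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thmL}
Every $C^\infty$ neighborhood of the unit ball contains a smooth strictly convex domain of revolution with property \PR.
\end{thm}

\begin{cor}
There are smooth strictly convex domains, arbitrarily close to the ball, on which the following holds.
\begin{enumerate}
\item For almost every $p\in(3,5)$, equation (\ref{NLS}) is unstable in the energy space $H^1_0$.
\item For every $p\in(3,5]$, there is no Lipschitz flow near $0$ in $H^1_0$.
\item For every $p\in[3,5]$, the least $s_0$ such that the flow is uniformly continuous on bounded subsets of $H^s_D$ for all $s\in(s_0,2)$ is $s_p$.
\item Estimate (\ref{Ps}) fails for every $s<1$, and the loss $\frac1q$ of \cite{BSS} is optimal for all its exponents.
\end{enumerate}
\end{cor}
The first three points follow from the theorems and from the local theory above $s_p$. For the last one, use (\ref{R}), with $q=r=4$ in the case of (\ref{Ps}).

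\begin{rem}
We do not know whether the exceptional null sets in Theorem \ref{thmNL} are empty. For $(p,s)=(5,1)$ we only disprove Lipschitz continuity. We do not prove blow up, and we make no claim about the ball itself.
\end{rem}

Property \PR{} requires the dispersion along the rays to be cancelled. We make shallow dents in the ball, so that the billiard has a chain of hyperbolic diameters. Each of them acts as a beam splitter. The chain is tuned so that many quasimodes, all large at the same point, have their eigenvalues in an arithmetic progression of step $N^{1-o(1)}$. The idea of compensating dispersion by many weak reflections is that of chirped mirrors in optics \cite{Sz}. We also use the string construction of billiards \cite{La} and the analysis of a barrier top \cite{CP,WWD}.

For the nonlinear problem we do not construct a flow. We select scales at which the best Strichartz constant is almost additive in time. At such scales every weak solution issued from an almost extremizer rotates with an explicit phase, which depends on the amplitude. The comparison is a relative energy argument in the spirit of \cite{St}, and the high frequencies are controlled by a recursion like the long time Strichartz estimates of \cite{Do}. The final decoherence argument is the one of \cite{BGTgafa,CCT}.

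Section \ref{secNL} contains the proof of Theorem \ref{thmNL}, and Section \ref{secL} that of Theorem \ref{thmL}. Two technical lemmas are proved in the Appendix.

\section{Proof of Theorem \ref{thmNL}}\label{secNL}

\subsection{Good scales}

We write $F(u)=|u|^{p-1}u$, $(g,h)=\Re\int g\bar h$, and
\[
q=p+1,\qquad\sigma=\tfrac32q-4,\qquad\kappa=\sigma-s(p-1)=(p-1)(s_p-s).
\]
Thus $\sigma\le5$ and $\frac\sigma q\le\frac56$, and $(p,s)\in\cD$ means $0<\kappa<\frac{p-1}4$.

If $g$ has frequency at most $M\ge1$, then $\|g\|_\infty\lesssim M^{3/2}\|g\|_2$ by Sobolev embedding. Our only dispersive input is the following estimate for such $g$ (see \cite{PV}, \cite{Pl} or \cite[Theorem 2.1]{BSS}):
\begin{equation}\label{L4}
\|S(t)g\|_{L^4((0,1/M)\times\Omega)}\lesssim M^{1/4}\|g\|_2 .
\end{equation}
The kernel of $(1-M^{-2}\Delta)^{-1}$ is dominated by the Euclidean one, so this operator maps $L^4$ to $L^\infty$ with norm $O(M^{3/4})$. Hence (\ref{L4}) gives
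\begin{gather}
\|S(t)g\|_{L^4((0,1/M);L^\infty)}\lesssim M\|g\|_2,\label{L4inf}\\
\int_0^\tau\|S(t)g\|_q^q\,dt\lesssim\tau M^\sigma\|g\|_2^q\qquad(\tau M\ge1).\label{crude}
\end{gather}

Given $L\ge1$, put $A=1-L^{-2}\Delta$ and $\n gk=\|A^{k/2}g\|_2$. For $R=1,2,4,\dots$, let $P_R$ be the spectral projector on $R\le A^{1/2}<2R$. Define
\[
Q(L,\tau)=\sup_{\n g1\le1}\int_0^\tau\|S(t)g\|_q^q\,dt,\qquad\cE(L,\tau)=\frac{Q(L,\tau)}{\tau L^\sigma}.
\]
The function $Q$ is nondecreasing and subadditive in $\tau$. Summing (\ref{crude}) over $R$ shows that $\cE\lesssim1$ when $\tau L\ge1$. This holds for all $q\in[4,7]$, since then $\sigma<q$.

\begin{Def}
A good sequence for $(p,s)$ consists of sequences $L\to\infty$, $\tau=L^{-\kappa+o(1)}$, $\epsilon\to0$ and $\Lambda\to\infty$, with $\Lambda\le L^\epsilon$, such that $Q=Q(L,\tau)$ satisfies
\begin{gather}
Q\ge\Lambda^{-\epsilon}\tau L^\sigma,\label{G1}\\
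Q(RL,\tau/m)\le\big(2m\max(R,R^{-1})\big)^{\epsilon}\,R^\sigma\,\frac Qm\label{G2}
\end{gather}
for all dyadic $R\in[\Lambda^{-1},\Lambda]$ and $m\in[1,\Lambda]$. It has level $\Theta$ if $\frac\Theta2<L^{-s(p-1)}Q\le\Theta$.
\end{Def}

Property \PR{} is used only through the next lemma, proved in Appendix \ref{appA}.

\begin{lem}\label{select}
Assume \PR. On every line $p=\mathrm{const}$ or $s=\mathrm{const}$, almost every point of $\cD$ has good sequences of all levels $\Theta\in\mathbb N^*$.
\end{lem}

The fundamental statement is the following.

\begin{prop}\label{rot}
Consider a good sequence for $(p,s)\in\cD$. There are finite sums of eigenfunctions $f$ with
\begin{equation}\label{freg}
\n f1=1,\qquad\n f{25/8}\le C_0,\qquad\|\mathbf 1_{L/C_0\le\sqrt{-\Delta}\le C_0L}\,f\|_2\ge1/C_0,
\end{equation}
where $C_0$ depends only on $p$ and $\Omega$, and with the following property. If $a>0$ and $\theta=a^{p-1}Q$ is bounded above and below along the sequence, then any weak solutions $u$ with data $af$ satisfy
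\[
\n{u(\tau)-aS(\tau)e^{-i\theta A}f}1=o(a).
\]
\end{prop}

We first deduce the theorem from it.

\begin{proof} (of Theorem \ref{thmNL})
Let $(p,s)$ be a point given by Lemma \ref{select}, and take a good sequence of level $\Theta$. Put $a=\rho'L^{-s}$, where $\rho'$ is a small fixed multiple of $\rho$. Then $\theta=a^{p-1}Q\sim\rho'^{\,p-1}\Theta$. Let $\gamma=(1+C_0^2)^{-1}$, and define $a'$ by $a'^{\,p-1}Q=\theta+\gamma$.

For large $\Theta$, the data $af$ and $a'f$ have norm at most $\rho$ in $H^s_D$, and their distance is $O(\rho/\theta)$. On the spectral window in (\ref{freg}) we have $\gamma\le\gamma A\le1$, hence $|a-a'e^{-i\gamma A}|\ge a\sin\gamma$. By Proposition \ref{rot}, the distance in $H^s_D$ between the solutions at time $\tau$ is at least $c\,aL^s=c\rho'$ for large $L$. Letting $\Theta\to\infty$ and extracting a diagonal sequence proves the first assertion.

For the second one, choose $s'>s$ such that $(p,s')$ is given by Lemma \ref{select}, and use the data built for $s'$. Their norms in $H^s_D$ are $O(L^{s-s'})$, and the quotient in the statement is at least $c\theta$.
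\end{proof}

In the rest of this section a good sequence is fixed, and $J$ is a fixed dyadic integer. The symbol $o(1)$ refers to $L\to\infty$. Implicit constants do not depend on $J$ or $\theta$, provided $L$ is large enough. Put $s_J=(Q/J)^{1/q}$. For $|I|\le2\tau/J$,
\begin{equation}\label{block}
\|S(t)P_Rg\|_{L^q(I\times\Omega)}\lesssim R^{\frac\sigma q+o(1)}s_J\|g\|_2,\qquad\|S(t)g\|_{L^q(I\times\Omega)}\lesssim s_J\n g{7/8}.
\end{equation}
Indeed, the first bound follows from (\ref{G2}) if $R\le\Lambda$, and from (\ref{crude}) and (\ref{G1}) if $R>\Lambda$. The second one follows by summation.

\subsection{Almost extremizers}

We call a sequence $f$ \emph{extremal} if $\n f1\to1$ and $\int_0^\tau\|S(t)f\|_q^q\,dt=(1+o(1))Q$. We write
\[
D_I(g)=\int_IS(-t)F(S(t)g)\,dt .
\]

\begin{lem}\label{EL}
Let $f$ be extremal, let $0\le\alpha<\beta\le1$ be fixed, and let $I=[\alpha\tau+h,\beta\tau+h]$ with $h=o(\tau)$. Then
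\[
\n{D_I(f)-(\beta-\alpha)QAf}{-1}=o(Q).
\]
\end{lem}

\begin{proof}
By (\ref{G2}), $Q(L,\tau/m)\le(1+o(1))Q/m$ for each fixed dyadic $m$. Covering $I$ by such intervals gives $Q(L,|I|)\le(\beta-\alpha+o(1))Q$. Covering $[0,\tau]\setminus I$ in the same way, and using that $f$ is extremal, we get
\[
(D_I(f),f)=\int_I\|S(t)f\|_q^q\,dt=(\beta-\alpha+o(1))Q .
\]
By H\"older's inequality and duality, $\n{D_I(f)}{-1}\le(\beta-\alpha+o(1))Q$. It remains to expand the square of the norm in the statement.
\end{proof}

\begin{lem}\label{regular}
There is an extremal sequence of finite sums of eigenfunctions which satisfies (\ref{freg}).
\end{lem}

\begin{proof}
Fix $\chi\in C_0^\infty(0,1)$ with integral $1$, and put
\[
Tf=Q^{-1}A^{-1}\int S(-t)\,G(t)\,dt,\qquad G(t)=\chi(t/\tau)F(S(t)f).
\]
Let $f$ be extremal. Approximating $\chi$ by step functions, Lemma \ref{EL} gives $\n{Tf-f}1=o(1)$. So $Tf$ is extremal too.

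Suppose moreover that $\n fk\lesssim1$, where $k=\frac78+2\gamma$ and $0\le\gamma\le1$. Let $h=\frac12(RL)^{-2}$. Then $\n{(S(h)-1)f}{7/8}\lesssim R^{-2\gamma}$, and (\ref{block}) with $J=1$ gives
\[
\|G(\cdot+h)-G\|_{L^{q'}}\lesssim R^{-2\gamma}Q^{p/q}.
\]
For $R\ge2$, the operator $S(h)-1$ has a bounded inverse on the range of $P_R$. Also
\[
(S(h)-1)\int S(-t)G(t)\,dt=\int S(-t)\big(G(t+h)-G(t)\big)\,dt .
\]
The dual of (\ref{block}) now yields $\|P_RATf\|_2\lesssim R^{\frac56+o(1)-2\gamma}$, a bound which is immediate for $R=1$. Therefore $\n{Tf}{k+1/4}\lesssim1$. Starting from $k=1$, finitely many iterations lead to $k=\frac{25}8$. We then truncate the eigenfunction expansion and normalize.

It remains to check the last bound in (\ref{freg}). By (\ref{G2}), the part of $f$ with frequency below $L/C_0$ contributes $O(C_0^{-1/4}Q^{1/q})$ to the $L^q((0,\tau)\times\Omega)$ norm of $S(t)f$. So does the part with frequency above $C_0L$, by the regularity of $f$. For large $C_0$, the middle part therefore has norm $\n\cdot1$ at least $\frac12$. Enlarging $C_0$ gives the claim.
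\end{proof}

\subsection{Estimates for weak solutions}

From now on $f$ is given by Lemma \ref{regular}, and $a,\theta,u$ are as in Proposition \ref{rot}. By (\ref{G1}), $a^{p-1}=L^{\kappa-\sigma+o(1)}$. By Sobolev embedding, $L^{-2}\|af\|_q^q\lesssim a^{p+1}L^{\sigma-1}$, which is $o(a^2)$ because $\kappa<1$. Conservation of mass and the energy inequality give
\begin{equation}\label{energy}
\sup_{t\ge0}\n{u(t)}1^2\le(1+o(1))a^2 .
\end{equation}

\begin{lem}\label{apriori}
For all $R\ge1$, $\int_0^\tau\|P_Ru\|_q^q\,dt\lesssim a^q\,\tau L^\sigma R^{\sigma-q}$.
\end{lem}

\begin{proof}
Put $\eta=aL$, $M=RL$ and $u_M=P_Ru$, so that $\|u_M\|_2\lesssim\eta/M$. The condition $\kappa<\frac{p-1}4$ gives
\begin{equation}\label{small}
\eta^{p-1}L^{\frac{p-5}4}=o(1).
\end{equation}
Let $n_M=1+(\tau\eta)^{-1}\|P_RF(u)\|_{L^1((0,\tau);L^2)}$. Split $(0,\tau)$ into $O(\tau Mn_M)$ intervals of length at most $1/M$, on each of which the $L^1L^2$ norm of $P_RF(u)$ is at most $\eta/M$. Duhamel's formula, (\ref{L4}) and (\ref{L4inf}) give
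\begin{equation}\label{nM}
\int_0^\tau\|u_M\|_4^4\,dt\lesssim\tau\eta^4M^{-2}n_M,\qquad\int_0^\tau\|u_M\|_\infty^4\,dt\lesssim\tau\eta^4Mn_M .
\end{equation}
Since $\|u_M\|_\infty\lesssim\eta M^{1/2}$, the lemma follows from the first inequality once we know that $n_M\le2$.

As $F(u)\in L^\infty H^{-1}$, we have $n_M\le C(u)M$. So for each $M_0$ the number $\mathfrak n=\sup_Mn_M/(1+M/M_0)$ is finite. Put $\tilde n_M=\mathfrak n(1+M/M_0)\ge n_M$. Write $u=v+w$, where $v=\sum_{M'\le M}u_{M'}$. We have $\|P_RF(v)\|_2\lesssim\|v\|_\infty^{p-1}\eta/M$, because $F(v)\in H^1_0$. Also $|F(u)-F(v)|\lesssim|v|^{p-1}|w|+|w|^p$, and $P_R$ maps $L^1$ to $L^2$ with norm $O(M^{3/2})$. Hence
\[
\|P_RF(u)\|_2\lesssim\frac\eta M\|v\|_\infty^{p-1}+M^{3/2}\|w\|_p^p .
\]
By (\ref{nM}) and H\"older's inequality in time,
\[
\int_0^\tau\|v\|_\infty^{p-1}dt\lesssim\tau\eta^{p-1}M^{\frac{p-1}4}\tilde n_M.
\]
Next we interpolate the first inequality in (\ref{nM}) with the $L^2$ bound if $p\le4$, and with the $L^\infty$ bound if $p\ge4$. This gives
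\[
\int_0^\tau\|u_{M'}\|_p^p\,dt\lesssim\tau\eta^pM'^{-\mu}\tilde n_{M'},\qquad\mu=\min(2,4-\tfrac p2).
\]
Since $\mu>1$, we can sum over $M'>M$, and $w$ satisfies the same bound with $M'=M$. Finally $\frac32-\mu\le\frac{p-5}4\le0$. So (\ref{small}) gives $n_M\le1+o(1)\tilde n_M$, uniformly in $M$ and $M_0$. Thus $\mathfrak n\le2$, and we let $M_0\to\infty$.
\end{proof}

\begin{lem}\label{short}
Assume that $\theta'=\theta/J$ is small. Let $I=[t_0,t_0+\tau/J]\subset[0,\tau]$ and $u_{\rm lin}(t)=S(t-t_0)u(t_0)$. There is $c>0$ such that
\[
\|u-u_{\rm lin}\|_{L^q(I\times\Omega)}\lesssim\theta'^{\,c}as_J,\qquad\sup_I\n{u-u_{\rm lin}}{7/8}\lesssim\theta'^{\,c}a .
\]
\end{lem}

\begin{proof}
Let $X=\|u\|_{L^q(I\times\Omega)}$, which is finite because $u\in L^\infty H^1_0$. We claim that
\begin{equation}\label{tail}
\|P_Ru\|_{L^q(I\times\Omega)}\lesssim R^{-1/8}\big(as_J+s_J^2X^p\big).
\end{equation}
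For $R>\Lambda^{1/7}$ this follows from Lemma \ref{apriori} and (\ref{G1}). For $R\le\Lambda^{1/7}$, split $I$ into $R^6$ equal intervals $I'$. By (\ref{G2}) with $m=JR^6$, the norm of $S(t)P_R:L^2\to L^q(I'\times\Omega)$ is at most $S_R=CR^{\frac{\sigma-6}q+o(1)}s_J$. By the Christ--Kiselev lemma \cite{CK}, which applies since $q'<q$, and by (\ref{energy}),
\[
\|P_Ru\|_{L^q(I'\times\Omega)}\lesssim S_R\,\frac aR+S_R^2\,\|u\|^p_{L^q(I'\times\Omega)}.
\]
Taking the $\ell^q$ norm over the intervals $I'$ gives (\ref{tail}).

Summing over $R$, we get $X\lesssim as_J+s_J^2X^p$. The same holds on every initial subinterval of $I$. Since $(as_J)^{p-1}s_J^2=\theta'$ is small, a continuity argument gives $X\lesssim as_J$. Duhamel's formula on $I$ and (\ref{block}) then give
\[
\|P_R(u-u_{\rm lin})\|_{L^\infty L^2}\lesssim R\,\theta'a,\qquad\|P_R(u-u_{\rm lin})\|_{L^q}\lesssim R^2\theta'as_J .
\]
These norms are also $O(a/R)$ and $O(R^{-1/8}as_J)$, by (\ref{energy}), (\ref{block}) and (\ref{tail}). We take the smaller bound for each $R$ and sum.
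\end{proof}

\subsection{Proof of the fundamental Proposition \ref{rot}}

Fix a large dyadic $J$. For $0\le l\le J$ put
\[
t_l=l\tau/J,\qquad G_l=aS(t_l)e^{-il\theta'A}f,\qquad d_l=a^{-1}\n{u(t_l)-G_l}1 .
\]
We have to show that $d_J\to0$. Let $Z_l=(u(t_{l+1}),AG_{l+1})-(u(t_l),AG_l)$. Since $(u(0),AG_0)=a^2$, (\ref{energy}) gives
\begin{equation}\label{rel}
a^2d_l^2\le o(a^2)+2\sum_{l'<l}|Z_{l'}| .
\end{equation}

Fix $l$, and write $G=G_l$, $g=u(t_l)$, $D=D_{[0,\tau/J]}$ and $G(t)=S(t-t_l)G$. By (\ref{freg}), for $0<h<1$,
\begin{equation}\label{taylor}
\n{e^{-ihA}G-G+ihAG}1\lesssim ah^{17/16},\qquad\n{AG}{9/8}\lesssim a .
\end{equation}
The equation gives $\frac d{dt}(u,AG(t))=(F(u),iAG(t))$. Also $G_{l+1}=e^{-i\theta'A}G(t_{l+1})$. Therefore
\[
Z_l=\int_{t_l}^{t_{l+1}}(F(u),iAG(t))\,dt-\theta'\big(Au(t_{l+1}),iAG(t_{l+1})\big)+O(a^2\theta'^{\,17/16}).
\]
By Lemma \ref{short}, (\ref{block}) and (\ref{taylor}), we may replace $u$ by $u_{\rm lin}$ in both terms. We obtain, for some $c>0$,
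\begin{equation}\label{Zl}
Z_l=\big(D(g)-\theta'Ag,\ iAG\big)+O(a^2\theta'^{\,1+c}).
\end{equation}

The map $D$ is the gradient of $\frac1q\int_0^{\tau/J}\|S(t)g\|_q^q\,dt$, so $D'$ is symmetric. On the ball $\n g1\le2a$, and as maps from $\n\cdot1$ to $\n\cdot{-1}$, we have $\|D'\|\lesssim\theta'$ and $\|D''\|\lesssim\theta'/a$. This follows from H\"older's inequality and (\ref{block}).

Now $e^{-ihA}=e^{-ih}S(hL^{-2})$, and $L^{-2}=o(\tau)$. So Lemma \ref{EL} applies to all the functions $e^{-ihA}G$, and for each fixed $h\in[0,1)$,
\[
\n{D(e^{-ihA}G)-\theta'Ae^{-ihA}G}{-1}=o(a).
\]
We subtract the case $h=0$, divide by $h$ and use (\ref{taylor}). This gives
\[
\n{(D'(G)-\theta'A)(iAG)}{-1}\lesssim a\theta'h^{1/16}+o(a)/h .
\]
As $h$ is arbitrary, the left hand side is $o(a)$.

We expand (\ref{Zl}) by Taylor's formula at $g=G$. By what precedes and the symmetry of $D'$, the terms of order zero and one are $o(a^2)$. The remainder is $O(\theta'a^2d_l^2)$. Thus (\ref{rel}) becomes
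\[
d_l^2\le o(1)+C\theta'\sum_{l'<l}\big(d_{l'}^2+\theta'^{\,c}\big).
\]
By the discrete Gronwall lemma, $d_J^2\le o(1)+C\theta e^{C\theta}(\theta/J)^c$. The quantity $d_J$ does not depend on $J$, and $J$ is arbitrarily large. This proves the proposition. \qed

\section{Refocusing waves: proof of Theorem \ref{thmL}}\label{secL}

The notation of this section is independent of that of Section \ref{secNL}. For $X\in\RR^3\setminus\{0\}$, let $\varphi\in[0,\frac\pi2]$ be the angle between $X$ and the line $\RR e_1$. We consider domains $\Omega=\{|X|<r(\varphi)\}$, where $r$ is close to $1$ in $C^2$ and equals $1$ near $0$ and $\frac\pi2$. They are strictly convex, and symmetric under $X\mapsto-X$.

\begin{prop}\label{modes}
Fix an integer $d\ge6$ and an open interval $I\subset(\frac\pi6,\frac\pi3)$. There is a Schwartz function $\psi$, with $\hat\psi$ supported in $3\le|\xi|\le4$, such that the following holds for all large integers $R$. Put
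\[
N=R^d,\quad K=R^{d-2},\quad\ve=R^{-1/2},\quad\psi_N(X)=N^{3/2}\psi(N(X-\ve e_1)).
\]
There is a function $r_R$, with $r_R-1\in C_0^\infty(I)$ tending to $0$ in $C^\infty$ as $R\to\infty$. There are at least $R^{d-3}$ solutions $V$ of $\Delta V+\lambda^2V=0$ in $\RR^3$, with distinct $\lambda^2\in\pi^2K\ZZ$ and $\lambda\sim N$, such that
\begin{equation}\label{three}
\|V\|^2_{L^2(|X|<2)}\lesssim\log N,\qquad|\langle V,\psi_N\rangle|\gtrsim N^{-1/2},\qquad\|V\|_{L^2(\partial\Omega)}\lesssim R/N
\end{equation}
whenever $r=r_R$ on $I$. The constants depend only on $d$ and $I$.
\end{prop}

\subsection{Proposition \ref{modes} implies Theorem \ref{thmL}}

Take disjoint intervals $I_j$ and $d_j\to\infty$. Choose $R_j$ so large that $r=1+\sum_j(r_{R_j}-1)$ converges in $C^\infty$, is as close to $1$ as we wish, and that the estimates below hold at each step. They are uniform with respect to the values of $r$ outside $I_j$. We fix $j$ and drop it from the notation.

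Let $(V_n,\lambda_n)$, $1\le n\le\mathcal N$, be the solutions given by the proposition, multiplied by unimodular constants so that $\langle V_n,\psi_N\rangle>0$. The function $v(t)=\sum_ne^{-it\lambda_n^2}V_n$ solves the free Schr\"odinger equation and has period $T_0=2/(\pi K)$. Multiply $\psi_N$ by a cutoff equal to $1$ on $|X|\le\frac12$ and supported in $|X|<\frac34$. This changes it by $O(N^{-\infty})$. If $\operatorname{dist}(t,T_0\ZZ)\le cN^{-2}$, then
\begin{equation}\label{peak}
|\langle v(t),\psi_N\rangle|\gtrsim\mathcal NN^{-1/2}\ge\mathcal N^{1/2}R^{-3/2}.
\end{equation}
Let $T=R^{-3}$. By Parseval's identity in time,
\[
\int_{-T_0}^T\|v\|^2_{L^2(\partial\Omega)}dt\lesssim T\mathcal NR^2N^{-2},
\]
and there is $t_0\in[-T_0,0]$ with $\|v(t_0)\|^2_{L^2(\Omega)}\lesssim\mathcal N\log N$.

For $0\le t\le T$, let $w(t')=S(t'-t)\psi_N$. Green's formula and the virial identity read
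\begin{gather*}
\frac d{dt'}\langle v,w\rangle=-i\int_{\partial\Omega}v\,\partial_\nu\bar w,\\
\frac d{dt'}\Im\int_\Omega\bar w\,X\cdot\nabla w=2\|\nabla w\|_2^2-\int_{\partial\Omega}(X\cdot\nu)|\partial_\nu w|^2 .
\end{gather*}
The second identity gives $\int_{t_0}^t\|\partial_\nu w\|^2_{L^2(\partial\Omega)}dt'\lesssim TN^2$. The first one then gives
\[
\langle S(t-t_0)v(t_0),\psi_N\rangle=\langle v(t),\psi_N\rangle+O(TR\,\mathcal N^{1/2}).
\]
The error is small compared with (\ref{peak}).

Let $\phi\in C_0^\infty(1,6)$ be equal to $1$ on $[2,5]$, with $0\le\phi\le1$. By finite speed of propagation for the wave equation, $\phi(\sqrt{-\Delta}/N)\psi_N=\psi_N+O(N^{-\infty})$. Let $f$ be the function $\phi(\sqrt{-\Delta}/N)S(-t_0)v(t_0)$, normalized in $L^2$. For $N^{-1}\le\tau\le T$, we have shown that $|\langle S(t)f,\psi_N\rangle|\ge R^{-2}$ on a subset of $(0,\tau)$ of measure at least $c\tau R^{-2}N^{-1}$. Since $\|\psi_N\|_{r'}\lesssim N^{\frac3r-\frac32}$ for $2\le r\le\infty$, this proves (\ref{R}) with $\delta=5/d$. \qed

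\subsection{The boundary}

We work in a meridian plane, with coordinates $y=(y_1,y_2)$, where $y_1$ runs along the axis. We write $\omega(\vt)=(\cos\vt,\sin\vt)$. Put $m=d^2$ and $P=2(m+1)^{d-2}$.

Choose points $\vt_0<\dots<\vt_{2P+1}$ in the interior of a compact interval $I'\subset I$. Choose a smooth function $W$ on $I'$ with the following properties.
\begin{itemize}
\item $W>0$ in each \emph{well} $(\vt_l,\vt_{l+1})$, and $W<0$ outside $[\vt_0,\vt_{2P+1}]$.
\item On a \emph{conic interval} around each $\vt_l$, $W=\sin^2(\vt-\alpha)-c$. At the \emph{necks} $\vt_1,\dots,\vt_{2P}$ we have $\alpha=\vt_l$ and $c=0$. At $\vt_0$ and $\vt_{2P+1}$, the zero of $W$ is simple.
\item $W=\sin^2\vt$ on a subinterval $I_f$ of the first well.
\end{itemize}
By adding multiples of bump functions supported away from $I_f$ and from the conic intervals, we let the actions
\[
H_l=\int_{\vt_l}^{\vt_{l+1}}\sqrt W\,d\vt,\qquad0\le l\le2P,
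\]
vary freely near fixed values $H_l^0$. All the constructions below are continuous in $H$, and all the estimates are uniform in $H$.

In a well, put $b=\ve\sqrt W$, and let $h$ be a primitive of $b$. Suppose that $|y|$ is near $1$ and that the polar angle $\varphi$ of $y$ is in a compact subset of the well. Then $\vt\mapsto y\cdot\omega(\vt)\pm h(\vt)$ has a nondegenerate maximum $\Phi_\pm(y)$ at a point $\vt_\pm(y)=\varphi\pm b(\varphi)/|y|+O(\ve^2)$. We define the boundary there by
\begin{equation}\label{string}
\Phi_+(y)+\Phi_-(y)=2 .
\end{equation}
This is a curve $|y|=r(\varphi)$, with $r-1=O(\ve)$ in $C^\infty$.

Over a conic interval, consider the ellipses with foci $\pm\ve\omega(\alpha)$,
\[
y(\eta)=A\cos(\eta-\alpha)\,\omega(\alpha)+B\sin(\eta-\alpha)\,\omega'(\alpha),\qquad A^2-B^2=\ve^2 .
\]
The function $g(\eta,\vt)=y(\eta)\cdot\omega(\vt)$ satisfies
\begin{equation}\label{kernel}
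g_{\eta\eta}=g_{\vt\vt},\qquad g_\eta^2-g_\vt^2=\ve^2\big(W(\eta)-W(\vt)\big).
\end{equation}
At $\vt_\pm$ we have $g_\vt=\mp b(\vt_\pm)$. It follows that $\frac d{d\eta}\Phi_\pm=g_\eta=\pm b(\eta)$. So $\Phi_++\Phi_-$ is constant on each ellipse, and (\ref{string}) is an arc of one of them. By symmetry, it is the same ellipse on both sides of a neck. We continue the boundary along these ellipses through all the points $\vt_l$. At the two ends of $I'$, inside $\{W<0\}$, we join it to the unit circle by a fixed cutoff. This defines $r_R$, once $H$ is chosen.

The constancy of $\Phi_++\Phi_-$ on the ellipse holds for all nearby values of $c$. Differentiating it in $c$, we find that $\int_{\vt_-}^{\vt_+}d\vt/b$ is constant on each elliptic arc. This integral is $2+O(\ve)$ everywhere. We claim that there is a smooth function $t(\vt)=2+O(\ve)$, equal to this constant on each conic interval (slightly shortened), such that a primitive $\zeta$ of $1/(tb)$ satisfies
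\begin{equation}\label{zeta}
\zeta(\vt_+)-\zeta(\vt_-)=1+O(N^{-1})\quad\text{in }C^1\text{ along the boundary.}
\end{equation}
To see this, start from any interpolation of the constants. The defect $\mathfrak d=\zeta(\vt_+)-\zeta(\vt_-)-1$, viewed as a function of $\vt_-$, is $O(\ve)$ in $C^\infty$ and vanishes on the conic intervals. Replacing $1/t$ by $1/t-\mathfrak d/2$ improves it by a factor $\ve$. After $2d$ steps we get (\ref{zeta}).

\subsection{The quasimodes}

Let $n\sim N$ be an integer, and let $\nu$ be a real number with $|\nu-n|\lesssim R^{-1}$. Put
\[
\lambda=\pi\nu,\qquad\beta=2\pi(n-\nu),\qquad k=\lambda\ve,\qquad e=\beta/\ve=O(R^{-1/2}).
\]
Note that $2\lambda+\beta=2\pi n$. In each well we consider the functions
\begin{equation}\label{WKB}
(t\sqrt W)^{-1/2}\Re\big(c\,e^{i(\lambda h+\beta\zeta)}\big),\qquad c\in\mathbb C .
\end{equation}
On a conic interval, they are the WKB solutions of
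\begin{equation}\label{ODE}
a''+(k^2W+k\mu)\,a=0,\qquad\mu=2e/t .
\end{equation}
We identify $\mathbb C$ with $\RR^2$, and denote by $\cR_\gamma$ the rotation of angle $\gamma$. The following connection formulas are proved in Appendix \ref{appB}.

\begin{lem}\label{connect}
Let $|\mu|\le1$, and let $k$ be large.
\begin{enumerate}
\item Let $W=\sin^2x$ near $x=0$, and put $\Psi(x)=k(1-\cos x)+\frac\mu2\log(2\sqrt k\tan\frac{|x|}2)$. There is $M(\mu)\in SL_2(\RR)$, smooth in $\mu$, such that $M(0)$ is not a rotation and the following holds. The real solutions of (\ref{ODE}) are parametrized linearly by $c\in\mathbb C$. They have $L^2$ norm $O(|c|\sqrt{\log k})$. Up to $O(|c|k^{-1}\log k)$, locally uniformly in $x\ne0$, they are equal to
\[
W^{-1/4}\Re(c\,e^{-i\Psi})\ \text{ for }x<0,\qquad W^{-1/4}\Re\big((M(\mu)c)\,e^{i\Psi}\big)\ \text{ for }x>0 .
\]
\item Let $W$ have a simple zero at $0$, with $W>0$ for $x>0$. There is a real solution, of $L^2$ norm $O(1)$, which is $O(k^{-\infty})$ with its derivatives locally in $x<0$, and which locally in $x>0$ is equal to
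\[
W^{-1/4}\cos\Big(\int_0^x\Big(k\sqrt W+\frac\mu{2\sqrt W}\Big)-\frac\pi4\Big)+O(k^{-1}).
\]
\end{enumerate}
\end{lem}

In the well number $l$, the phases normalized as in this lemma at its two ends differ by
\begin{equation}\label{psil}
\psi_l=kH_l+e\,(\tau_l+\tau_l'\log k).
\end{equation}
Here $\tau_l$ and $\tau'_l$ are bounded, continuous in $H$, and independent of $n$ and $\nu$. Let $M_l$ be the matrix of the neck $\vt_l$. We define the mismatch between the two ends of the chain by
\begin{equation}\label{Xi}
\Xi=\arg\big(\cR_{\psi_{2P}}M_{2P}\cdots\cR_{\psi_1}M_1\cR_{\psi_0}\,e^{-i\pi/4}\big)-\frac\pi4\pmod\pi .
\end{equation}

\begin{lem}\label{quasi}
If $\Xi=O(N^{-1})$, there is a solution $V$ of $\Delta V+\lambda^2V=0$ satisfying (\ref{three}).
\end{lem}

\begin{proof}
We glue the solutions of Lemma \ref{connect} to functions (\ref{WKB}), using cutoffs placed near those ends of the conic intervals which lie in wells. We also cut off inside $\{W<0\}$. Since $\Xi=O(N^{-1})$, we obtain a real function $a\in C_0^\infty(I')$ with the following properties. It solves (\ref{ODE}) on slightly shortened conic intervals. On compact subsets of the wells it has the form (\ref{WKB}), with $|c|\sim1$, up to $O(k^{-1}\log k)$. Finally, $\|a\|_2^2\lesssim\log N$ and $a^{(j)}=O(k^{j+1})$.

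For $\varpi\in\mathbb S^2$, let $\vt$ be the angle between $\varpi$ and $e_1$. Put
\[
V(X)=\lambda\Re\int_{\mathbb S^2}\frac{a(\vt)}{\sqrt{\sin\vt}}\,e^{i\lambda X\cdot\varpi}\,d\varpi .
\]
The first bound in (\ref{three}) is the classical $L^2$ estimate for such integrals \cite[Theorem 7.1.26]{Ho}.

\emph{The second bound.} Take $\hat\psi\ge0$, supported in the cone $\{\vt\in I_f\}$ and not identically zero on $|\xi|=\pi$. We may assume $\lambda/N\to\pi$, which is the only case used below. Then
\[
\langle V,\psi_N\rangle=\frac\lambda{2N^{3/2}}\int_{\mathbb S^2}\frac{a(\vt)}{\sqrt{\sin\vt}}\,e^{ik\cos\vt}\,\hat\psi(\lambda\varpi/N)\,d\varpi .
\]
On $I_f$ we have $\lambda h=-k\cos\vt+\mathrm{const}$, and $\beta\zeta$ varies by $O(e)$. So one of the two exponentials in (\ref{WKB}) gives a nonoscillating integral, of modulus at least a positive constant. The other one gives $O(k^{-\infty})$.

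\emph{Reduction of the third bound to the plane.} An integration by parts in a region where the phase $X\cdot\varpi$ is not stationary gains a factor $k/\lambda=\ve=N^{-1/(2d)}$. Hence $V=O(N^{-\infty})$ on the part of the boundary where $\varphi\notin I$. As $V$ is even, it remains to consider boundary points with $y_1>0$ and $\varphi\in I$. There
\[
V=2\pi\lambda\Re\int a(\vt)\sqrt{\sin\vt}\;e^{i\lambda y_1\cos\vt}J_0(\lambda y_2\sin\vt)\,d\vt .
\]
We have $J_0(z)=2(2\pi z)^{-1/2}\Re\big(e^{i(z-\pi/4)}(1+j(z))\big)$, where $j$ is a symbol of order $-1$. The exponential $e^{-iz}$ produces the phase $|y|\cos(\vt+\varphi)$, which is not stationary. On the boundary curve, the phase $y(\varphi)\cdot\omega(\vt)$ has a nonvanishing mixed derivative. So H\"ormander's $L^2$ estimate for oscillatory integral operators \cite{Ho2} gives
\begin{equation}\label{Hor}
\Big\|\lambda^{1/2}\int a_1(\vt)\,e^{i\lambda y(\varphi)\cdot\omega(\vt)}d\vt\Big\|_{L^2(I)}\lesssim\|a_1\|_2,
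\end{equation}
also in the presence of a smooth amplitude. The contribution of $j$ is therefore $O(N^{-1}\sqrt{\log N})$ in $L^2$. It suffices to show that
\[
w(y)=\lambda^{1/2}\Re\Big(e^{-i\pi/4}\int a(\vt)\,e^{i\lambda y\cdot\omega(\vt)}d\vt\Big)
\]
is $O(R/N)$ in $L^2$ on the boundary curve.

\emph{Inside a well.} By nonstationary phase and (\ref{Hor}), we may replace $a$ by (\ref{WKB}), at the cost of $O(k^{-1}\log k)$ in $L^2$. Stationary phase then gives
\[
w=\sqrt{\tfrac\pi2}\,\Im\Big(c\,G_+e^{i(\lambda\Phi_++\beta\zeta(\vt_+))}+\bar c\,G_-e^{i(\lambda\Phi_--\beta\zeta(\vt_-))}\Big)+O(\lambda^{-1}),
\]
where $G_\pm^2=\ve\zeta'(\vt_\pm)/D_\pm$ and $D_\pm=y\cdot\omega(\vt_\pm)\mp b'(\vt_\pm)$. By (\ref{string}) and (\ref{zeta}), the sum of the two phases is $2\lambda+\beta+O(N^{-1})=2\pi n+O(N^{-1})$.

We now compare the amplitudes. Differentiating the equation of the critical points along the boundary gives $D_\pm\,d\vt_\pm=dy\cdot\omega'(\vt_\pm)$. By (\ref{string}), $dy$ is orthogonal to $\omega(\vt_+)+\omega(\vt_-)$, and this vector is parallel to $\omega'(\vt_+)-\omega'(\vt_-)$. Hence $D_+d\vt_+=D_-d\vt_-$. Together with (\ref{zeta}), this gives $G_+=G_-+O(N^{-1})$. The two terms are thus complex conjugate up to $O(N^{-1})$. We conclude that $w=O(k^{-1}\log k)$ in $L^2$ over compact subsets of the wells.

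\emph{Near the points $\vt_l$.} On an elliptic arc, (\ref{kernel}) gives
\[
(\partial_\eta^2+k^2W(\eta))e^{i\lambda g}=(\partial_\vt^2+k^2W(\vt))e^{i\lambda g}.
\]
We integrate by parts in $\vt$, and use nonstationary phase outside the conic interval. It follows that $\eta\mapsto w(y(\eta))$ solves (\ref{ODE}) up to $O(N^{-\infty})$. We already know that $w$ is small on a subinterval lying in a well.

At a neck, the first part of Lemma \ref{connect} then bounds $w$ on the whole arc by $O(k^{-1}\log^{3/2}k)$ in $L^2$.

At an end, let $a_0$ be the solution given by the second part of the lemma. Over compact subsets of $\{W<0\}$, and beyond $I'$, the function $w$ is $O(N^{-\infty})$ with its derivatives, because $a$ is negligible there. So the Wronskian of $w$ and $a_0$ is $O(N^{-\infty})$. Hence $w-\gamma a_0$ has Cauchy data $O(N^{-\infty})$ at a point of the well, for some constant $\gamma$. The energy estimate for (\ref{ODE}) propagates this bound up to the zero of $k^2W+k\mu$, and the maximum principle extends it beyond. Thus $w=\gamma a_0+O(N^{-\infty})$ on the whole arc, and $\gamma=O(k^{-1}\log k)$.

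Since $k^{-1}\log^{3/2}k\le R/N$, the lemma is proved.
\end{proof}

\subsection{Choice of the eigenvalues and of the actions}

For $z\in[-1,1]^{d-2}$, define
\[
n(z)=N+\sum_{i=1}^{d-2}R^{i+1}z_i,\qquad\nu(z)^2=n(z)^2-\sum_{i+j\le d-3}R^{i+j+2}z_iz_j .
\]
As functions of $z$, both $n/N-1$ and $\beta=2\pi(n-\nu)$ are $O(R^{-1})$ in $C^\infty$. Let
\[
Z=\{z:\ Rz_i\in\ZZ,\ 0\le z_i\le R^{-1/d}\}.
\]
This set has at least $R^{(d-2)(1-1/d)}\ge R^{d-3}$ elements. For $z\in Z$, the numbers $Rz_i$ are digits of $n(z)$ in base $R$. So the $n(z)$ are distinct multiples of $R$, and the $\nu(z)$ are distinct. The sum subtracted from $n(z)^2$ contains all the terms of its expansion which are not visibly divisible by $K$. Therefore $\lambda^2=\pi^2\nu(z)^2\in\pi^2K\ZZ$. In view of Lemma \ref{quasi}, Proposition \ref{modes} follows from the next lemma.

\begin{lem}
For large $R$, one can choose $H=H^0+O(R^{-1/2})$ so that $\Xi=O(N^{-1})$ for all $z\in Z$.
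\end{lem}

\begin{proof}
\emph{A model independent of $R$.} Let $\Xi_0$ be the function (\ref{Xi}) of the phases $\psi_l$, with all the $M_l$ replaced by $M(0)$. Up to rotations on both sides, which we absorb in the phases, $M(0)=\mathsf D=\operatorname{diag}(\varkappa,\varkappa^{-1})$ with $\varkappa>1$. We group the necks in consecutive pairs, and give the phase $\frac\pi2+\theta_l$ to the well inside the pair number $l$. We have
\[
\mathsf D\,\cR_{\pi/2+\theta}\,\mathsf D=\cR_{\pi/2}\,\mathsf D^{-1}\cR_\theta\,\mathsf D .
\]
This matrix acts on arguments by
\[
\gamma\mapsto\gamma+\tfrac\pi2+\theta\,(\varkappa^2\cos^2\gamma+\varkappa^{-2}\sin^2\gamma)+O(\theta^2).
\]
In particular each pair is a rotation when $\theta_l=0$.

Let $(v_l,\gamma_l)$, $1\le l\le P$, enumerate $\{0,\dots,m\}^{d-2}\times\{0,\frac\pi4\}$. We take the remaining phases to be affine functions of $z$, with gradients in $2\pi\ZZ^{d-2}$. We choose them so that, for $\theta=0$, the argument entering the pair number $l$ is $2\pi v_l\cdot z+\gamma_l$, and $\Xi_0$ vanishes identically. Finally we add a parameter $\theta_0$ to the last phase. All the phases now have the form
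\begin{equation}\label{model}
\psi_l^0(z,\theta)=2\pi w_l\cdot z+c_l(\theta),\qquad w_l\in\ZZ^{d-2},
\end{equation}
with $c_l$ affine in $\theta=(\theta_0,\dots,\theta_P)$.

At $\theta=0$, the functions $\partial_{\theta_l}\Xi_0$ span $1$ and all the $\cos(4\pi v_l\cdot z)$ and $\sin(4\pi v_l\cdot z)$. Their complex span contains the products $\prod_i(e^{4\pi iz_i}-1)^{j_i}$ with $j_i\le m$. Let $\mathcal T_0(\theta)$ be the Taylor polynomial of degree $m$ of $\Xi_0$ at $z=0$. We have shown that $\mathcal T_0(0)=0$ and that $\mathcal T_0'(0)$ is surjective.

\emph{Realization of the model.} Define $H_l=H_l(\theta)$ by
\[
S_l:=\pi\ve H_l=\frac{2\pi j_l}R+2\pi\sum_iw_{l,i}R^{-i-1}+\frac{c_l(\theta)}N ,
\]
where $j_l$ is the integer nearest to $R\ve H_l^0/2$. Then $H_l=H_l^0+O(R^{-1/2})$. We have $kH_l=nS_l-\beta S_l/2\pi$. So for $z\in Z$, the phase (\ref{psil}) is congruent modulo $2\pi$ to
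\[
\psi^R_l(z,\theta)=2\pi\sum_iw_{l,i}\sum_{j\le i}R^{j-i}z_j+c_l(\theta)\frac nN-\frac{\beta S_l}{2\pi}+e\,(\tau_l+\tau_l'\log k).
\]
This expression makes sense for all $z\in[-1,1]^{d-2}$. It is smooth in $z$ and continuous in $\theta$. As $R\to\infty$, it converges to (\ref{model}) in $C^\infty_z$, uniformly for small $\theta$. Likewise $M_l=M(2e/t)$ converges to $M(0)$.

Let $\Xi_R(z,\theta)$ be the function (\ref{Xi}) built from the $\psi_l^R$ and the $M_l$. Its Taylor polynomial $\mathcal T_R(\theta)$ is continuous and converges uniformly to $\mathcal T_0(\theta)$. Restrict $\theta$ to a small ball in a subspace on which $\mathcal T_0'(0)$ is bijective. By Brouwer's degree theory, $\mathcal T_R$ has a zero there for large $R$. For this $\theta$ and for $z\in Z$,
\[
\Xi=\Xi_R(z,\theta)=O(|z|^{m+1})=O(R^{-d})=O(N^{-1}).\qedhere
\]
\end{proof}

\begin{center}
{\bf APPENDIX: proofs of two technical lemmas}
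\end{center}
\appendix

\section{Proof of Lemma \ref{select}}\label{appA}

Fix $\Theta$ and a compact segment in the relative interior of the intersection of $\cD$ with the given line. We parametrize it by $z=p$ or by $z=-s$. In both cases $\kappa'(z)\ge\frac14$.

Let $N,\delta$ be given by \PR, and put $\ell=\log N$. Increasing $\delta$, we may assume that $\delta\ell\to\infty$. Put $\gamma=\delta^{1/4}$ and $\epsilon_1=\delta^{1/8}$. Let $\mathcal L$ be the set of $L=2^iN$, $i\in\ZZ$, with $|\log(L/N)|\le\gamma\ell$. We consider $N^{-1+\gamma}\le\tau\le N^{-\delta}$ and $4\le q\le7$. From (\ref{R}) with $r=q$, and from
\begin{equation}\label{LL}
Q(L',\tau)\ge\min(1,L'/L)^q\,Q(L,\tau),
\end{equation}
we get, for $L\in\mathcal L$,
\[
\log\cE(N,\tau)\ge-C\delta\ell,\qquad-C\gamma\ell\le\log\cE(L,\tau)\le C .
\]
By H\"older's inequality, $\frac1q\log Q$ is a convex function of $\frac1q$. Since $\frac1q\log(\tau L^\sigma)$ is affine in $\frac1q$, the function $\frac1q\log\cE$ is convex as well. A bounded convex function is Lipschitz on compact subintervals. Hence, for fixed $L$ and $\tau$, $\log\cE$ is Lipschitz in $z$ with constant $C\gamma\ell$. If $p$ is fixed, it does not depend on $z$ at all. It follows that
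\[
B_z(L,\tau)=L^{-s(p-1)}Q(L,\tau)=L^\kappa\tau\,\cE(L,\tau)
\]
satisfies $\partial_z\log B_z\ge\ell/5$ for large $N$.

Let $\tau_z(L)$ be the largest power of $2$ with $B_z(L,\tau)\le\Theta$. Then $\tau_z(L)=L^{-\kappa+o(1)}$, and $B_z(L,\tau_z(L))>\Theta/2$ by subadditivity. Moreover $\tau_z(L)$ is nonincreasing in $z$. Put
\[
\Psi(z)=\max_{L\in\mathcal L}\Big(\log\cE(L,\tau_z(L))-\epsilon_1|\log(L/N)|\Big).
\]
We have $-C\delta\ell\le\Psi\le C$. By subadditivity, $\cE(L,\tau/2)\ge\cE(L,\tau)$. So $\Psi(z)+C\gamma\ell z$ is nondecreasing, with total variation $O(\gamma\ell)$. By the weak type maximal inequality, outside a set of measure $O(\gamma/\epsilon_1)=o(1)$,
\begin{equation}\label{sun}
\Psi(z+h)\le\Psi(z)+\epsilon_1\ell h\quad\text{whenever $h>0$ and $z+h$ is in the segment.}
\end{equation}
Almost every interior point $z$ therefore satisfies (\ref{sun}) for infinitely many $N$. We fix such a point and such $N$.

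Let $L$ realize the maximum, and put $\tau=\tau_z(L)$, $\Lambda=N^{\sqrt\delta}$, and $\epsilon=C\epsilon_1$ with $C$ large. Since $\Psi\ge-C\delta\ell$, we have $\log\cE(L,\tau)\ge-C\delta\ell$, which gives (\ref{G1}). For the same reason $|\log(L/N)|\le C\delta^{7/8}\ell$.

Let $R$ and $m$ be as in (\ref{G2}). Put $L'=RL\in\mathcal L$, $\tau'=\tau/m$ and $Y=2m\max(R,R^{-1})$. By (\ref{LL}) and subadditivity, $B_z(L',\tau')\ge\Theta Y^{-C}$. So there is $h\le C\ell^{-1}\log Y=o(1)$ such that $B_{z+h}(L',\tau')>\Theta$, and then $\tau_{z+h}(L')\le\tau'$. We use in turn the Lipschitz bound in $z$, the monotonicity of $\cE$ along powers of $2$, and (\ref{sun}):
\begin{align*}
\log\cE(L',\tau')&\le C\gamma\ell h+\Psi(z+h)+\epsilon_1|\log(L'/N)|\\
&\le\log\cE(L,\tau)+C\epsilon_1\log Y .
\end{align*}
This is (\ref{G2}). A countable union over $\Theta$ and over segments finishes the proof. \qed

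\section{Proof of Lemma \ref{connect}}\label{appB}

The second assertion is the Airy approximation at a simple turning point, applied to $W+\mu/k$ (see \cite[Chapter 11]{Ol}). Its error is $O(k^{-1})$, uniformly in $\mu$. One only has to expand the action, which is a smooth function of $\mu/k$, to first order.

For the first assertion, consider Weber's equation $Y''+(z^2+\mu)Y=0$. Its real solutions satisfy
\[
Y=|z|^{-1/2}\Re\Big(c_\pm e^{\pm i(\frac{z^2}2+\frac\mu2\log|z|)}\Big)+O(|z|^{-5/2})\qquad(z\to\pm\infty),
\]
uniformly for $|\mu|\le1$ \cite{Ol}. We define $M(\mu)$ by $c_+=M(\mu)c_-$. It is smooth in $\mu$, and it has determinant $1$ because the Wronskian is constant.

For $\mu=0$, the even and odd solutions are $\sqrt z\,J_{\mp1/4}(z^2/2)$ for $z>0$. They are asymptotic to multiples of $z^{-1/2}\cos(\frac{z^2}2-\frac\pi8)$ and $z^{-1/2}\cos(\frac{z^2}2-\frac{3\pi}8)$. So $M(0)$ maps $e^{i\pi/8}$ to $e^{-i\pi/8}$, and $-e^{3i\pi/8}$ to $e^{-3i\pi/8}$. It is not a rotation.

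Now put
\[
\xi(x)=2\sin\frac x2-\frac\mu k\cdot\frac{\log\cos(x/2)}{4\sin(x/2)} .
\]
This is a smooth change of variable near $0$, and a direct computation gives
\begin{gather*}
\xi'^2(k^2\xi^2+k\mu)=k^2\sin^2x+k\mu+O(1),\\
\frac{k\xi^2}2+\frac\mu2\log(\sqrt k|\xi|)=\Psi(x)+O(k^{-1}).
\end{gather*}
The functions $k^{1/4}\xi'^{-1/2}Y(\sqrt k\,\xi)$ therefore solve (\ref{ODE}) up to a bounded potential, and they have the stated asymptotics. They are $O((|x|+k^{-1/2})^{-1/2})$, and a basis of them has Wronskian of size $k$. The Volterra equation for the exact solutions thus gives a relative error
\[
O\Big(k^{-1}\int\frac{dx}{|x|+k^{-1/2}}\Big)=O(k^{-1}\log k).
\]
The same pointwise bound gives the $L^2$ estimate. \qed

\end{document}
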